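\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Entropy and chirality of hard triangles near close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $N$ non-overlapping unit equilateral triangles, free to translate and rotate, that cover all but a fraction $\delta$ of a large square. Simulations disagree on whether such triangles break mirror symmetry when $\delta$ is small. We prove, uniformly in large $N$, that they do so on every length scale $o(\delta^{-1/2})$. Neighbouring triangles are shifted along their common side by a distance of order $\sqrt\delta$, and in a typical region of this size almost all shifts have the same handedness. We also show that the entropy per triangle is $\frac{11}{4}\log\delta+O(1)$. The free-volume law, which predicts the coefficient $3$, is therefore false for triangles.
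\end{abstract}
\maketitle

\section{Introduction and overview}

\subsection{Packings of triangles}
By a \textbf{triangle} we mean a closed equilateral triangle of side one in the plane. A triangle $T$ is determined by its centre $c_T$ and an angle modulo $2\pi/3$. It has area $a:=\sqrt3/4$ and inradius $r:=1/(2\sqrt3)$. A \textbf{packing} is a collection of triangles with disjoint interiors. The distance between two triangles will mean the distance between their centres.

Given $N\geq1$ and $\delta\in(0,1)$, let $\Lambda$ be a square of area $aN/(1-\delta)$, and let $\Omega_{N,\delta}$ be the set of packings of $N$ triangles in $\Lambda$. Each such packing leaves a fraction $\delta$ of $\Lambda$ uncovered. The \textbf{hard triangle model} is the uniform probability measure $\mathbf P_{N,\delta}$ on $\Omega_{N,\delta}$.

A triangle has mirror symmetry, and so does the edge-to-edge tiling by triangles. Nevertheless, Zhao, Bruinsma and Mason \cite{ZBM} found left-handed and right-handed domains in dense suspensions of triangular platelets, and conjectured that the cause is entropy. Carmichael and Shell \cite{CS} attributed the effect to the rounded corners of the platelets, and saw no symmetry breaking in simulations of perfect triangles. Gantapara, Qi and Dijkstra \cite{GQD} then reported that perfect triangles do form chiral domains, at packing fractions above $0.89$.

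This leaves two questions. Does entropy alone make perfect triangles chiral? If so, where does the additional entropy come from? We show that chiral order is present on length scales which diverge as $\delta\to0$, and we trace it to a collective sliding motion which changes the leading term of the entropy.

Throughout, $c$, $C$ and $\delta_0$ are positive absolute constants, the first two of which may vary from line to line. The constants in $O(\cdot)$ are also absolute. We always assume
\begin{equation}\label{eq:standing}
0<\delta\leq\delta_0\qquad\text{and}\qquad N\geq\delta^{-3}.
\end{equation}
In particular, our results apply in the thermodynamic limit, where $N\to\infty$ with $\delta$ fixed.

\subsection{Volumes of packings and the equation of state}
We give $\Omega_{N,\delta}$ the $3N$-dimensional Lebesgue measure on centres and angles, divided by $N!$, and write $\Vol_{N,\delta}$ for its total mass.

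The \textbf{free-volume law} \cite{SW,DCST} asserts that near close packing each degree of freedom is confined to an interval of length of order $\delta$. For triangles it predicts a volume of order $\delta^3$ per particle. Our first result gives the true order.

\begin{thm}\label{thm:vol}
We have
\[
(c\,\delta^{11/4})^N\leq\Vol_{N,\delta}\leq(C\delta^{11/4})^N.
\]
\end{thm}

The entropy $\mathcal S:=\lim_{N\to\infty}N^{-1}\log\Vol_{N,\delta}$ exists and is a concave function of the specific area $v:=a/(1-\delta)$. This follows from the standard subadditivity argument \cite[Chapter 3]{Ruelle}, in which the angles play no role. The \textbf{reduced pressure} is $Z(\delta):=v\,\mathrm d\mathcal S/\mathrm dv$, with the derivative taken from the right. In these terms the free-volume law reads $\delta Z(\delta)\to3$.

\begin{cor}\label{cor:pressure}
For small $\delta$ we have $c\leq\delta Z(\delta)\leq C$ and
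\[
\int_\delta^{\delta_0}Z(x)\,\mathrm dx=\frac{11}{4}\log\frac1\delta+O(1).
\]
Hence $11/4$ is the only possible limit of $\delta Z(\delta)$, and the free-volume law fails.
\end{cor}

\subsection{Random packings and their handedness}
We measure chirality by the lateral shift between neighbours, which is the observable used in \cite{ZBM}. Write $x\wedge y:=x_1y_2-x_2y_1$.

\begin{df}
Let $T$ be a triangle in a packing, let $D$ be its nearest neighbour, and let $\nu$ be the outward unit normal of $T$ that maximises $\ip{c_D-c_T}{\nu}$. The \textbf{offset} and the \textbf{handedness} of $T$ are
\[
s(T):=(c_D-c_T)\wedge\nu\qquad\text{and}\qquad\chi(T):=\operatorname{sgn}s(T).
\]
\end{df}

These are almost surely well defined. They change sign under a reflection, so a uniformly chosen triangle has each handedness with probability $1/2$.

The rows of a tiling can slide freely past one another, so density alone does not force neighbours to line up. Our next result says that they nearly do, but that their offsets are far larger than the gaps of order $\delta$ between them.

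\begin{thm}\label{thm:offset}
With $\mathbf P_{N,\delta}$-probability at least $1-e^{-N}$, for every $\lambda\in[2,1/\delta]$, all but at most $CN/\log\lambda$ triangles satisfy
\[
\lambda^{-1}\sqrt\delta\leq|s(T)|\leq\lambda\sqrt\delta.
\]
\end{thm}

Our main result concerns the signs of the offsets.

\begin{thm}\label{thm:chiral}
With $\mathbf P_{N,\delta}$-probability at least $1-e^{-N}$, the following holds for every $R\in[1,\frac12\delta^{-1/2}]$. One can discard at most
\[
\frac{CN}{\log\big(1/(R\sqrt\delta)\big)}
\]
triangles so that any two remaining triangles within distance $R$ have the same handedness.
\end{thm}

\begin{cor}\label{cor:order}
Choose a triangle uniformly from a packing with law $\mathbf P_{N,\delta}$, and let $M_R$ be the average of $\chi$ over the triangles within distance $R\geq1$ of it. If $\delta\to0$ and $R\sqrt\delta\to0$, then $M_R$ converges in distribution to a uniform element of $\{-1,+1\}$.
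\end{cor}

Two stronger statements are not proved here. We do not show that chiral order has infinite range at fixed $\delta$, which would give a phase transition in the sense of Gibbs measures. Nor do we show that $\delta Z(\delta)$ converges.

\subsection{Further discussion of related work}
The earlier work on chirality of hard triangles is experimental, numerical or approximate, and we know of no previous proof of chiral order at any scale. Mart\'inez-Rat\'on and Velasco \cite{MV} studied cell theories for the twisted crystal, in which a particle moves in a cage of fixed neighbours. Such theories cannot see the collective motion used below. The histograms of lateral shifts in \cite{CS,GQD} do not split into two peaks for perfect triangles. This is compatible with Theorem \ref{thm:chiral}, which concerns correlations between signs.

The free-volume law goes back to Salsburg and Wood \cite{SW}. Donev, Connelly, Stillinger and Torquato \cite{DCST} discuss it for finite packings of nonspherical particles, and study packings with motions that are blocked only at second order. Soft modes are also known to select ground states and alter equipartition in frustrated magnets \cite{CHS}. Theorem \ref{thm:vol} exhibits an effect of this kind in the thermodynamic limit, with no lattice structure assumed.

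The convex functions in our lower bound are the hives of Knutson and Tao \cite{KT}, and the proof that they produce packings is a variant of Minty's argument for monotone maps \cite{Minty}. Hadas and Peled \cite{HP} resolved a sliding degeneracy for $2\times2$ squares on the lattice $\mathbb Z^2$, where the outcome is columnar order. Rigorous ordering results for continuum hard particles include \cite{BLRW}, for specially designed nonconvex shapes, and \cite{BMP}, for discs in the hyperbolic plane.

\subsection{Overview}
The later sections are arranged as follows.
\begin{itemize}
\item In Section \ref{sec:heur} we explain the exponent $11/4$ informally.
\item In Section \ref{sec:lower} we build packings from hives and prove the lower bound in Theorem \ref{thm:vol}.
\item In Section \ref{sec:local} we describe the local geometry of an arbitrary dense packing.
\item In Section \ref{sec:upper} we prove the upper bound in a weighted form, and deduce Corollary \ref{cor:pressure} and Theorem \ref{thm:offset}.
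\item In Section \ref{sec:arms} we use a conservation law and planarity to prove Theorem \ref{thm:chiral} and Corollary \ref{cor:order}.
\end{itemize}

\section{The exponent $11/4$ and hives}\label{sec:heur}

This section is heuristic, and none of the proofs depend on it.

The edge-to-edge tiling has $3N/2$ edges and $N/2$ vertices for every $N$ triangles. Opening a gap of width $x$ along an edge, or tilting two neighbours by an angle $x$, wastes an area of order $x$. This confines the $N$ angles and the $3N/2$ gaps to the scale $\delta$. There remain $N/2$ degrees of freedom, in which neighbours slide along their common sides.

Sliding opens a hexagonal hole at each vertex, as in Figure \ref{fig:wheel}. The area of a hole is quadratic in the slides, so the slides may be as large as $\sqrt\delta$. This suggests the volume
\[
\delta^{N}\cdot\delta^{3N/2}\cdot(\sqrt\delta)^{N/2}=\delta^{11N/4}.
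\]

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.6]
\foreach \i in {0,...,5}{
\begin{scope}[rotate=60*\i]
\filldraw[fill=black!12] (240:0.25) -- ++(0:1) -- ++(240:1) -- cycle;
\path (240:0.25) ++(-30:0.577) node {$T_{\i}$};
\end{scope}}
\begin{scope}[xshift=3.2cm,xscale=-1]
\foreach \i in {0,...,5}{
\begin{scope}[rotate=60*\i]
\filldraw[fill=black!12] (240:0.25) -- ++(0:1) -- ++(240:1) -- cycle;
\end{scope}}
\end{scope}
\end{tikzpicture}
\caption{Six triangles around a hole, with positive slides on the left and negative slides on the right.}
\label{fig:wheel}
\end{figure}

The six slides around a hole must have a common sign, or two of the triangles would overlap. The factor $(\sqrt\delta)^{N/2}$ is therefore available only after a handedness has been chosen. The slides are then the jumps in slope of a convex or concave function that is affine on each tile. Such a function is a \textbf{hive}, and the holes are congruent to the cells of the corresponding honeycomb \cite{KT}.

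\section{Packings from hives: proof of the lower bound}\label{sec:lower}

Let $J$ be the anticlockwise rotation by $\pi/2$. The construction rests on the following observation.

\begin{lemma}\label{lem:minty}
Let $H:\mathbb R^2\to\mathbb R$ be convex, and affine with gradient $\nabla H_t$ on each tile $t$ of a tiling. Then the translated tiles $t+J\nabla H_t$ have disjoint interiors.
\end{lemma}

\begin{proof}
Suppose $x+J\nabla H_t=x'+J\nabla H_{t'}$, with $x$ and $x'$ interior to $t$ and $t'$. Put $z:=\nabla H_t-\nabla H_{t'}$, so that $x-x'=-Jz$. By convexity the affine function $y\mapsto\ip{y-x'}{z}$ is nonnegative on $t$. It vanishes at the interior point $x$, so $z=0$. Hence $x=x'$ and $t=t'$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:vol}]
Put $\eta:=\delta/10$ and $\omega:=\sqrt\eta$. Consider the edge-to-edge tiling by equilateral tiles $t$ of side $1+\eta$, with centres $c_t$.

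The points $(I+\omega J)c_t$ have density $a^{-1}(1+\eta)^{-3}$. By \eqref{eq:standing}, between $N$ and $N+C\delta N$ of them lie in $\Lambda$ at distance at least $2$ from its boundary. Let $\mathcal T$ consist of $N$ of the corresponding tiles. Let $V$ be the set of vertices whose six tiles all belong to $\mathcal T$. Then $\#V\geq N/2-C\delta N$.

Let $\xi$ be a function on the vertices that vanishes outside $V$ and takes values in $\omega\mathbb Z\cap[0,1/100]$. There are at least $(100\omega)^{-\#V}$ such functions. Set
\[
H(x):=\omega\big(\tfrac12|x|^2+\xi(x)\big)
\]
at each vertex $x$, and extend $H$ and $\xi$ affinely to the tiles. Then $\nabla H_t=\omega(c_t+\nabla\xi_t)$ and $|\nabla\xi_t|\leq1/25$. Across any edge the normal derivative of $H$ increases by at least $\omega(2r-2/25)>0$. So $H$ is convex, and Lemma \ref{lem:minty} applies.

For $t\in\mathcal T$, place a triangle whose centre and angle are both within $\eta/100$ of those of $t+J\nabla H_t$. It lies inside that translated tile, so we obtain an element of $\Omega_{N,\delta}$. Its centre is within $O(\omega)$ of $(I+\omega J)c_t$, so the packing determines which triangle belongs to which tile. Each $\xi$ thus gives a set of packings of volume at least $(c\eta^3)^N$.

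These sets are disjoint. Indeed, if $\xi\neq\xi'$, some edge joins a vertex of $V$ where $|\xi-\xi'|\geq\omega$ to a vertex where $\xi=\xi'$. A tile containing this edge belongs to $\mathcal T$, and its two translations differ by at least $\eta/(1+\eta)$. Therefore
\[
\Vol_{N,\delta}\geq(c\eta^3)^N(100\sqrt\eta)^{-N/2+C\delta N}\geq(c\,\delta^{11/4})^N.\qedhere
\]
\end{proof}

\section{The local geometry of dense packings}\label{sec:local}

Everything in this section is deterministic. A packing is \textbf{$F$-tight at $T$} if it leaves an area at most $F$ uncovered in the disc of radius $10$ about $c_T$.

\subsection{Facing sides and wheels}
Take a side of $T$ with outward normal $\nu$ and a side of $D$ with outward normal $\nu'\neq\nu$. With $m:=(\nu-\nu')/|\nu-\nu'|$, define their \textbf{tilt}, \textbf{gap} and \textbf{slide} by
\[
\alpha:=|\nu+\nu'|,\qquad g:=\ip{c_D-c_T}{m}-2r,\qquad s:=(c_D-c_T)\wedge m.
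\]
All three are symmetric in the two sides. The sides \textbf{face} each other if $\alpha\leq10^{-3}$, $|g|\leq10^{-3}$ and $|s|\leq0.9$.

\begin{lemma}\label{lem:slit}
Suppose the packing is $F$-tight at $T$. Any facing pair involving a triangle within distance $5$ of $T$ satisfies $\alpha+|g|\leq CF$.
\end{lemma}

\begin{proof}
Take $m$ to be vertical. The two sides are graphs of affine functions, over intervals whose intersection $I$ has length at least $0.09$. Their vertical separation $f$ is affine, has slope at least $\alpha$ in modulus, and equals $g+O(\alpha)$. On $I$ we have $0\leq f<0.01$, the first inequality because the triangles do not overlap.

The slit between the sides is uncovered over the middle third of $I$. To see this, suppose a third triangle contained a point of that part of the slit, and shrink it by the factor $0.02$ about this point. The copy lies over $I$ and cannot cross either side, so it lies in the slit. But the slit is too thin to contain it.

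Hence $f\leq CF$ at the midpoint of $I$. Since $f$ is affine and nonnegative, $f\leq CF$ on all of $I$, which gives the result.
\end{proof}

A \textbf{corner} is a pair $(T,p)$, where $p$ is a vertex of $T$. Crossing $T$ anticlockwise around $p$, we enter through the \textbf{first} side of the corner and leave through its \textbf{second} side. Each side is the first side of one corner and the second side of another.

\begin{df}
A \textbf{wheel} is a cyclic sequence of corners $(T_i,p_i)$, $i\in\mathbb Z/6\mathbb Z$, in which the second side of each faces the first side of the next. We write $s_i$ for the slide between $T_i$ and $T_{i+1}$. The \textbf{sign} of the wheel is $+1$ if $\sum_is_i\geq0$, and $-1$ otherwise.
\end{df}

\begin{lemma}\label{lem:compact}
There is $\varepsilon_0>0$ such that the following hold whenever the packing is $\varepsilon_0$-tight at $T$.
\begin{enumerate}
\item[(a)] Each side of $T$ faces a side with $|s|\leq0.6$.
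\item[(b)] If the second side of a corner of $T$ faces a side with $|s|\leq0.7$, then this pair is part of a wheel through that corner with all $|s_i|\leq0.8$.
\item[(c)] In any wheel containing $T$ the six triangles are distinct, and no other triangle meets the closed $\varepsilon_0$-neighbourhood of the convex hull of $p_0,\ldots,p_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
First suppose that the disc of radius $10$ is completely covered. By Lemma \ref{lem:slit}, facing sides near $T$ are collinear and overlap in a segment. At a vertex $p$ near $T$, each triangle containing $p$ contributes an angle $\pi/3$ or $\pi$. This leaves two cases.

In the first case six corners meet at $p$. They form a wheel whose slides vanish.

In the second case three corners fill a half-plane at $p$, and $p$ is interior to a side $[q^-,q^+]$ of a fourth triangle. Each $q\in\{q^-,q^+\}$ is then interior to a side of one of the first three triangles. So three corners fill the opposite half-plane at $q$. The corners at $p$ and $q$ form a cycle with slides $(s,0,0,s,0,0)$, where $|s|=|p-q|$, and it is a wheel if $|s|\leq0.9$. The two choices of $q$ give values of $s$ that have opposite signs and differ by $1$.

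The second side of a corner at $p$ is covered by the sides that follow it in these cycles, so no other side can face it. The same holds for first sides. This proves (a) with $|s|\leq0.5$ and (b) with $|s_i|\leq0.7$. It also shows that every wheel is one of the cycles just described, since one nonzero slide determines all six corners. The six triangles of such a wheel cover a neighbourhood of $p$, or of the segment $[p,q]$, so no other triangle meets that point or segment.

Now suppose the lemma fails along a sequence $\varepsilon_0\to0$. Fix the position of $T$, and pass to a subsequence along which the nearby triangles converge. The limit covers the disc, distinct triangles have distinct limits, and wheels converge to wheels. The wheels and facing pairs found above satisfy the required inequalities strictly, so they persist along the sequence. This is a contradiction in each of (a), (b) and (c).
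\end{proof}

\subsection{The hexagonal holes}
Given a wheel, let $u_0$ be the unit vector from $p_0$ along the second side of $(T_0,p_0)$. Let $u_i$ be its rotation by $i\pi/3$, so that $u_{i+1}=u_i+u_{i+2}$. The next lemma says that every wheel resembles one of those in Figure \ref{fig:wheel}, although its hole need not be regular.

\begin{lemma}\label{lem:hex}
Consider a wheel of sign $\sigma$, and suppose the packing is $F$-tight at $T_0$ with $F\leq\varepsilon_0$. There are $\ell_0,\ldots,\ell_5\geq0$ such that
\begin{equation}\label{eq:hex}
s_i=\sigma\ell_i+O(F)\qquad\text{and}\qquad\ell_i+\ell_{i+1}=\ell_{i+3}+\ell_{i+4}
\end{equation}
for all $i$. Moreover,
\begin{equation}\label{eq:area}
|s_is_j|\leq CF\qquad\text{whenever }i\not\equiv j\pmod3.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slit}, the vertices of $T_i$ are $p_i$, $p_i+u_{i-1}$ and $p_i+u_i$, up to errors $O(F)$. Also
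\begin{equation}\label{eq:step}
p_{i+1}-p_i=s_iu_i+O(F).
\end{equation}
Put $b_i:=s_i+s_{i+1}$, write $x^\pm$ for positive and negative parts, and define
\[
\Psi(s):=\Big|\sum_is_iu_i\Big|+\sum_i\min(s_i^+,s_{i+1}^-)+\sum_i\min(b_i^+,b_{i+1}^-).
\]

We claim that $\Psi(s)\leq CF$. For the first term, sum \eqref{eq:step} over $i$. Next, if $s_i>0>s_{i+1}$, then up to $O(F)$ the point $p_{i+1}$ lies on a side of $T_i$ and on a nonparallel side of $T_{i+2}$. Its distance from their endpoints is at least $\min(s_i,|s_{i+1}|,0.1)-O(F)$. The two triangles therefore overlap unless $\min(s_i,|s_{i+1}|)\leq CF$. Finally, if $b_i>0>b_{i+1}$, then
\[
p_{i+3}-p_i=b_iu_i+|b_{i+1}|u_{i-1}+O(F),\qquad b_i+|b_{i+1}|=s_i-s_{i+2}\leq1.8.
\]
The midpoint of $p_i$ and $p_{i+3}$ then lies at depth at least $c\min(b_i,|b_{i+1}|)-O(F)$ in both $T_i$ and $T_{i+3}$. This proves the claim.

Now let $s\in\mathbb R^6$ be any vector with $\Psi(s)=0$. The equation $\sum_is_iu_i=0$ is equivalent to $b_i=b_{i+3}$ for all $i$. We show that $s$ cannot have entries of both signs. If it did, we could assume that $s_0>0$ is followed by $k$ zeros and then a negative entry.
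\begin{itemize}
\item If $k=0$ or $k=1$, then the second or third term of $\Psi$ is positive.
\item If $k=2$, then $b_3=b_0>0$ gives $s_4>0$, and $b_4=b_1=0$ gives $s_5<0$. So the second term is positive.
\item If $k\geq3$, then $b_3\leq0<b_0$.
\end{itemize}
Thus the zero set of $\Psi$ is the union of two polyhedral cones, given by $\sum_is_iu_i=0$ together with $s\geq0$ or $s\leq0$.

Both $\Psi$ and the $\ell^\infty$ distance to its zero set are continuous, piecewise linear and positively homogeneous. Comparing them on the rays of a common simplicial subdivision shows that the distance is at most $C\Psi$. This gives \eqref{eq:hex} for some sign $\sigma$. If that is not the sign of the wheel, then all $s_i=O(F)$, and we may take all $\ell_i=0$ instead.

For \eqref{eq:area}, let $P$ be the convex, possibly degenerate, hexagon that starts at $p_0$ and has edge vectors $\sigma\ell_iu_i$. Its vertices are $p_i+O(F)$. Up to $O(F)$, the supporting line along its $i$th edge separates $P$ from $T_i$ if $\sigma=1$, and from $T_{i+1}$ if $\sigma=-1$. By Lemma \ref{lem:compact}(c), the points of $P$ at distance more than $CF$ from its boundary are therefore uncovered. So $P$ has area $O(F)$. Its area is at least $c\,\ell_i\ell_j$ for any two nonparallel edges, and \eqref{eq:area} follows.
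\end{proof}

A slide much longer than $\sqrt F$ forces the nearby triangles into rows.

\begin{cor}\label{cor:rows}
In Lemma \ref{lem:hex}, if $|s_0|\geq\sqrt F>0$, then $s_1,s_2,s_4,s_5$ and $s_3-s_0$ are all $O(F/|s_0|)$.

Suppose that the packing is $F$-tight at $T$ and $D$, with $0<F\leq\varepsilon_0$, and that they have facing sides with $\sqrt F\leq|s|\leq0.7$. Let $u$ be a unit vector along this side of $T$. Then each of the four translates $T\pm u$ and $D\pm u$ agrees with a triangle of the packing up to $O(F/|s|)$.
\end{cor}

\begin{proof}
The first statement follows from \eqref{eq:hex} and \eqref{eq:area}. For the second, Lemma \ref{lem:compact}(b) gives a wheel with $T_0=T$ and $T_1=D$. By \eqref{eq:step} we have $T_4=T-u_0$ and $T_3=D-u_0$, up to $O(F/|s|)$. Exchanging $T$ and $D$ replaces $u_0$ by $-u_0+O(F)$ and gives the other two translates.
\end{proof}

\subsection{Partners}
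Now fix a packing in $\Omega_{N,\delta}$. Let $F_T$ be $\delta$ plus the uncovered area in the disc of radius $100$ about $c_T$, where points outside $\Lambda$ count as uncovered. The packing is $F_T$-tight at every triangle within distance $90$ of $T$. Each point lies in boundedly many of these discs, so
\begin{equation}\label{eq:sumF}
\sum_TF_T\leq C(\delta N+\sqrt N)\leq C\delta N.
\end{equation}

A side may face two others, and we need a symmetric rule for choosing between them. Given $\tau\in[0.4,0.6]$, call two facing sides \textbf{partners} if their slide lies in $(-\tau,1-\tau)$. We also call their triangles partners.

Fix a large absolute constant $K$, and then a small absolute constant $\varepsilon_1<\varepsilon_0^2/9$. Call $T$ \textbf{regular} if $F_T\leq\varepsilon_1$ and no facing pair within distance $50$ of $T$ has a slide within $KF_T$ of $-\tau$ or $1-\tau$. For uniformly chosen $\tau$, the probability that $T$ is irregular is $O(F_T)$. By \eqref{eq:sumF} we may choose $\tau$, measurably in the packing, so that
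\begin{equation}\label{eq:irregular}
\#\{T:T\text{ is irregular}\}\leq C\delta N.
\end{equation}

\begin{lemma}\label{lem:partner}
Let $T$ be regular. For every triangle within distance $30$ of $T$, each side has exactly one partner, and each corner lies in exactly one wheel whose six facing pairs are partners.
\end{lemma}

\begin{proof}
Write $F:=F_T$, and consider a side within distance $40$ of $T$. Two different sides facing it have slides differing by at least $1-CF$, or their triangles would overlap. For large $K$, regularity allows at most one of them to be a partner.

By Lemma \ref{lem:compact}(a) there is a facing side with $|s|\leq0.6$. If it is not a partner, then $|s|\geq0.4$, and Corollary \ref{cor:rows} gives a facing side with slide $s-\operatorname{sgn}(s)+O(F)$. By regularity this one is a partner.

Given a corner, apply Lemma \ref{lem:compact}(b) to its second side and the partner of that side. Suppose that some slide $s_j$ of the resulting wheel is not that of a partner pair. Then $0.4\leq|s_j|\leq0.8$. By Corollary \ref{cor:rows} and regularity, $s_{j+3}$ is not that of a partner pair either, and the other four slides are $O(F)$. So we may take $j\in\{1,2\}$, and then $T_0,\ldots,T_j$ are successive partners.

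The true partner of the second side of $(T_j,p_j)$ has a slide of modulus at least $0.2-O(F)$. Apply Lemma \ref{lem:compact}(b) to this pair. By Corollary \ref{cor:rows} and regularity, all six pairs of the new wheel are partners. Uniqueness of partners shows that this wheel contains the original corner, and that it is the only such wheel.
\end{proof}

From now on, all slides and wheels are those formed by partners.

\section{Volumes of packings: proofs of Theorems \ref{thm:vol} and \ref{thm:offset}}\label{sec:upper}

\subsection{Ordering the triangles}
Given a unit vector $e$, the \textbf{height} of $T$ is $\ip{c_T}{e}$. A triangle \textbf{precedes} another if its height is smaller. Call $T$ \textbf{orderly} if it is regular, $F_T\leq\delta^{3/4}$, and its height differs by more than $\delta^{1/4}$ from that of every other triangle within distance $2$.

For uniformly chosen $e$, the last condition fails with probability $O(\delta^{1/4})$. By \eqref{eq:sumF} and \eqref{eq:irregular}, we may choose $e$ measurably so that
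\begin{equation}\label{eq:orderly}
\#\{T:T\text{ is not orderly}\}\leq C\delta^{1/4}N.
\end{equation}

Let $T$ be orderly. The vector from $c_T$ to the centre of a partner deviates from the corresponding normal by at most $\arctan(0.6/(2r))+O(F_T)<47^\circ$. Any two slides of $T$ are consecutive in a wheel, so by \eqref{eq:area} two of the three deviations are below $1^\circ$. Consecutive vectors thus make angles less than $170^\circ$. It follows that either one or two partners precede $T$.

We call an orderly triangle \textbf{locked} if two partners precede it, and \textbf{loose} if only one does. In the second case the side facing that partner is its \textbf{base}. Let $N_1$ and $N_2$ be the numbers of loose and locked triangles. Counting each partner pair at its later member, and using \eqref{eq:orderly}, we find
\[
N_1+N_2\geq(1-C\delta^{1/4})N,\qquad N_1+2N_2\geq(\tfrac32-C\delta^{1/4})N.
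\]
Consequently
\begin{equation}\label{eq:count}
\tfrac52N_1+3N_2\geq(\tfrac{11}{4}-C\delta^{1/4})N.
\end{equation}

The next quantity measures how well the earlier triangles predict the position of a loose triangle $T$ along its base:
\[
d_T:=\min_{X,\nu}\ \operatorname{dist}\big(\ip{c_T-c_X}{\nu},\,r\mathbb Z\big).
\]
Here $X$ ranges over the triangles that precede $T$ and lie within distance $2$ of it, and $\nu$ ranges over the two normals of $T$ other than that of its base.

\begin{lemma}\label{lem:d}
Let $T$ be loose, with slide $s$ at its base. Suppose the packing is $F$-tight at $T$ and at its partners, where $0<F\leq\delta^{3/4}$. Then $d_T\leq C(|s|+F)$. If $|s|\geq\sqrt F$, then also $d_T\leq CF/|s|$. In particular, $d_T\leq C\sqrt{F_T}$.
\end{lemma}

\begin{proof}
If $X$ is the preceding partner, then $\ip{c_T-c_X}{\nu}=r+O(|s|+F)$. This is the first bound.

If $|s|\geq\sqrt F$, Corollary \ref{cor:rows} gives two triangles with centres $c_T\pm u+O(F/|s|)$. The error is $O(\delta^{3/8})$ and $T$ is orderly, so one of them precedes $T$. Take it as $X$, and note that $\ip{u}{\nu}=\pm3r$.
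\end{proof}

\subsection{A weighted upper bound}
To obtain information about typical packings, we bound the volume with an additional weight. Define
\[
W:=\sum_{T\text{ loose}}\log^+\big(\sqrt\delta/d_T\big),
\]
which is finite almost everywhere.

\begin{lemma}\label{lem:weighted}
The integral of $e^{W/2}$ over $\Omega_{N,\delta}$ is at most $(C\delta^{11/4})^N$.
\end{lemma}

\begin{proof}
Divide $\Lambda$ into at most $CN$ square cells of side at most $1/10$. A cell contains at most one centre, so we may name triangles by their cells. This accounts for the factor $1/N!$.

The \textbf{parents} of a locked triangle are its two preceding partners. Those of a loose triangle are its preceding partner and a triangle $X$ attaining $d_T$. The \textbf{label} of a packing records:
\begin{itemize}
\item the occupied cells, which triangles are locked or loose, and the cells of their parents;
\item for each triangle, the integer $i_T:=\lfloor\log_2(F_T/\delta)\rfloor\geq0$;
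\item for each loose triangle, the integer $j_T:=\lfloor\log_2^+(\sqrt\delta/d_T)\rfloor\geq0$.
\end{itemize}
Parents lie at bounded distance, so there are at most $C^N$ possibilities for the first item.

Fix a label and the positions of the parents of $T$, and put $f:=2^{i_T}\delta$. If $T$ is orderly, Lemma \ref{lem:slit} confines its angle to a set of length $O(f)$. Given the angle, each preceding partner confines $\ip{c_T}{\nu}$ to an interval of length $O(f)$, for some normal $\nu$ of $T$.

A locked triangle has two such constraints, with different normals. For a loose triangle, Lemma \ref{lem:d} and the definition of $j_T$ give $d_T\leq C2^{-j_T}\sqrt f$. This confines a second normal coordinate to boundedly many intervals of that length. The volume available to $T$ is therefore at most
\[
Cf^3\ \text{ if it is locked},\qquad C2^{-j_T}f^{5/2}\ \text{ if it is loose},\qquad C\ \text{ otherwise}.
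\]

For any label that occurs, the parent relation is acyclic. We may thus integrate out the triangles one at a time, each before its parents. By \eqref{eq:count} and the bound $\delta^{-C\delta^{1/4}}\leq C$, the packings with this label have volume at most
\[
(C\delta^{11/4})^N\prod_T2^{3i_T}\prod_{T\text{ loose}}2^{-j_T}.
\]
On these packings $e^{W/2}\leq C^N\prod2^{j_T/2}$, so the weighted sum over the $j_T$ contributes at most $C^N$. By \eqref{eq:sumF} we have $\sum_T2^{i_T}\leq CN$. The sum over the $i_T$ therefore contributes at most
\[
e^{CN}\Big(\sum_{i\geq0}2^{3i}e^{-2^i}\Big)^N\leq C^N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol} and Corollary \ref{cor:pressure}]
Since $W\geq0$, Lemma \ref{lem:weighted} gives the upper bound in the theorem. The lower bound was proved in Section \ref{sec:lower}.

Regard $\mathcal S$ as a function of $x:=v-a$, which is of order $\delta$. Then $\mathcal S(x)=\frac{11}{4}\log x+O(1)$. For a large constant $A$ and small $x$, concavity gives
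\[
\frac cx\leq\frac{\mathcal S(Ax)-\mathcal S(x)}{(A-1)x}\leq\mathcal S'(x)\leq\frac{\mathcal S(x)-\mathcal S(x/2)}{x/2}\leq\frac Cx.
\]
Thus $c\leq\delta Z\leq C$. Also $\mathrm d\mathcal S/\mathrm d\delta=Z/(1-\delta)=Z+O(1)$, and integration gives the remaining claim.
\end{proof}

Combining Lemma \ref{lem:weighted} with the lower bound and Markov's inequality, we obtain a constant $C_1$ such that
\begin{equation}\label{eq:W}
\mathbf P_{N,\delta}(W\leq C_1N)\geq1-e^{-N}.
\end{equation}
The rest of the paper concerns a fixed packing with $W\leq C_1N$.

\subsection{The size of the slides}
The next lemma shows that a slide of the wrong order contributes to $W$.

\begin{lemma}\label{lem:witness}
Let $2\leq\lambda\leq\delta^{-1/10}$. Suppose that $F_X\leq\lambda\delta$, that all triangles within distance $5$ of $X$ are orderly, and that some slide of $X$ has modulus outside $[\lambda^{-2}\sqrt\delta,\lambda^2\sqrt\delta]$. Then some loose triangle $T$ within distance $5$ of $X$ has $d_T\leq C\sqrt\delta/\lambda$.
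\end{lemma}

\begin{proof}
We use the local estimates with $F=\lambda\delta$. Put $\gamma:=\sqrt\delta/\lambda$, so that $F\leq\gamma$.

\textbf{Case 1: some triangle within distance $2$ of $X$ has a slide $s$ with $|s|>\lambda^2\sqrt\delta$.} Let $D$ and $E$ be this partner pair, with $D$ preceding $E$. We have $F/|s|\leq\gamma$, so by \eqref{eq:area} their other four slides are $O(\gamma)$. If $D$ is loose, its base carries one of these slides, and $d_D=O(\gamma)$ by Lemma \ref{lem:d}.

If $D$ is locked, its other two partners precede it. The vectors from $E$ to its other two partners are the negatives of the corresponding vectors from $D$, up to $O(\gamma)$. So neither of these partners precedes $E$. Thus $E$ is loose with slide $s$ at its base, and $d_E\leq CF/|s|\leq C\gamma$.

\textbf{Case 2: all slides of triangles within distance $2$ of $X$ have modulus at most $\lambda^2\sqrt\delta\leq\delta^{3/10}$.} Then $X$ belongs to a partner pair $D,E$ with $|s|\leq\gamma$. Again let $D$ precede $E$. If $E$ is loose, then $d_E=O(\gamma)$.

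Otherwise $E$ has a second preceding partner $D'$. The vectors from $D$ to its partners are the negatives of those from $E$, up to $O(\delta^{3/10})$, and the same is true for $D'$. This error is much smaller than $\delta^{1/4}$. Hence $D$ and $D'$ are both loose, and their bases are nearly parallel to the third side of $E$. Let $\nu$ be the normal of the side of $E$ that faces $D'$. Then
\[
\ip{c_D-c_{D'}}{\nu}=\ip{c_D-c_E}{\nu}-\ip{c_{D'}-c_E}{\nu}=-r-2r+O(\gamma).
\]
Both $D$ and $D'$ have a normal $-\nu+O(F)$, and it is not the normal of the base. The later of the two is the required triangle $T$.
\end{proof}

Call $T$ \textbf{$\lambda$-good} if it is regular, $F_T\leq\lambda\delta$, and every slide of every triangle within distance $3$ of $T$ has modulus in $[\lambda^{-2}\sqrt\delta,\lambda^2\sqrt\delta]$.

\begin{lemma}\label{lem:good}
Let $2\leq\lambda\leq\delta^{-1/10}$. All but $CN/\log\lambda$ triangles are $\lambda$-good. If $T$ is $\lambda$-good, then $s(T)$ equals one of its slides up to $O(\lambda\delta)$, and every slide in each of its three wheels has sign $\chi(T)$.
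\end{lemma}

\begin{proof}
For the count we may assume that $\lambda$ is large. Since $W\leq C_1N$, at most $CN/\log\lambda$ loose triangles have $d_T\leq C\sqrt\delta/\lambda$. By Lemma \ref{lem:witness}, a triangle that is not $\lambda$-good lies within bounded distance of one of these, or of a triangle that is not orderly, or of a triangle $X$ with $F_X>\lambda\delta$. The count follows from \eqref{eq:sumF} and \eqref{eq:orderly}.

Let $T$ be $\lambda$-good. Since $\lambda^{-2}\sqrt\delta$ is much larger than $\lambda\delta$, \eqref{eq:hex} shows that the slides in each wheel of $T$ have one sign. Any two of these wheels share a slide, so the three signs agree.

The partners of $T$ have centres $c_T+2r\nu+o(1)$ as $\delta\to0$, where $\nu$ runs over its normals. Every other centre is at distance at least $r$ from the set $T$. A point with this property that is within $2r+o(1)$ of $c_T$ must be within $o(1)$ of some $c_T+2r\nu$. Distinct centres are at least $2r$ apart, so the nearest neighbour of $T$ is a partner. By Lemma \ref{lem:slit}, $s(T)$ equals the corresponding slide up to $O(\lambda\delta)$.
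\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:offset}]
For bounded $\lambda$ the statement holds by taking $C$ large. Otherwise, use \eqref{eq:W} and apply Lemma \ref{lem:good} with $\lambda^{1/10}$ in place of $\lambda$.
\end{proof}

\section{Arms and chiral order: proof of Theorem \ref{thm:chiral}}\label{sec:arms}

Lemma \ref{lem:good} gives chiral order on bounded scales. Its exceptional set is too large to rule out domain walls on the scale $\delta^{-1/2}$. We reach that scale by reading the second equation in \eqref{eq:hex} as the conservation of a flow.

\subsection{Arms}
Let $\mathcal K$ be the set of corners of regular triangles. Write $\kappa^*$ for the corner opposite $\kappa$ in its wheel. For $\kappa\in\mathcal K$ and $j\in\{1,2\}$, let $\tilde\kappa$ be the corner whose $j$th side is the partner of the $j$th side of $\kappa$, and set
\[
\Phi_j\kappa:=\tilde\kappa^{\,*}.
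\]
These operations are well defined by Lemma \ref{lem:partner}. In the edge-to-edge tiling, $\Phi_j$ translates a corner by one step along its $j$th side.

An \textbf{arm} of length $n$ from $\kappa$ is a sequence $\kappa=\kappa_0,\ldots,\kappa_n$ in $\mathcal K$, with $\kappa_{i+1}\in\{\Phi_1\kappa_i,\Phi_2\kappa_i\}$, whose wheels all have the same sign.

\begin{lemma}\label{lem:arms}
Let $h>0$. Consider the corners in $\mathcal K$ whose two slides have the sign of their wheel and modulus at least $h$. All but at most $Cn\delta N/h$ of them have an arm of length $n$.
\end{lemma}

\begin{proof}
We treat positive wheels; for negative ones, replace positive parts by negative parts. Let $w_j(\kappa)$ be the positive part of the slide on the $j$th side of $\kappa$, and put $w:=w_1+w_2$. By construction,
\begin{equation}\label{eq:transfer}
w_j(\kappa)=w_j\big((\Phi_j\kappa)^*\big).
\end{equation}
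Each corner in $\mathcal K$ has at most one preimage under each $\Phi_j$.

Define a killed Markov chain on the corners in $\mathcal K$ that have $w>0$ and lie in positive wheels. From $\kappa$ it proposes the move to $\kappa'=\Phi_j\kappa$ with probability $w_j(\kappa)/w(\kappa)$. It is killed if $\kappa'\notin\mathcal K$, or if the wheel of $\kappa'$ is negative. In the remaining case it moves to $\kappa'$ with probability $\min\{1,w(\kappa')/w((\kappa')^*)\}$, and is killed otherwise.

Start the chain with the measure $w$. If its current measure is at most $w$, then by \eqref{eq:transfer} the mass proposed to $\kappa'\in\mathcal K$ is at most $w((\kappa')^*)$. The mass accepted there is at most $w(\kappa')$. So the measure remains at most $w$ at all times.

Now consider the mass killed in one step at a corner $\kappa'$ of a triangle $T$.
\begin{itemize}
\item If $T$ is irregular, this mass is $O(1)$.
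\item If $T$ is regular and the wheel is negative, it is at most $w((\kappa')^*)$.
\item If $T$ is regular and the wheel is positive, it is at most $(w((\kappa')^*)-w(\kappa'))^+$.
\end{itemize}
In the last two cases the bound is $O(F_T)$, by \eqref{eq:hex}. By \eqref{eq:sumF} and \eqref{eq:irregular}, the total mass killed in $n$ steps is at most $Cn\delta N$. A corner with no arm of length $n$ loses all its initial mass within $n$ steps, and each corner in the statement has initial mass at least $h$.
\end{proof}

\subsection{Comparison with the triangular lattice}
To show that arms must meet, we draw them on the edge-to-edge tiling.

\begin{lemma}\label{lem:develop}
There are constants $C_2,C_3$ with the following property. Let $R\geq1$ and $n:=\lceil C_2R\rceil$, and suppose that every triangle within distance $C_3R$ of $T$ is regular.
\begin{enumerate}
\item[(a)] There are at least $cR^2$ triangles within distance $R$ of $T$, and each is joined to $T$ by fewer than $n$ partner steps.
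\item[(b)] Let $t$ be a tile of the edge-to-edge tiling. There is a map $\pi$ from the tiles within distance $10n$ of $t$, with their sides and corners, into the packing. It satisfies $\pi(t)=T$, preserves the cyclic order of sides, and sends coinciding sides of adjacent tiles to partners.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\varepsilon_1<\varepsilon_0^2/9$, there is no uncovered disc of radius $\varepsilon_0/3$ near a regular triangle. Moving outwards from $T$, we see that every point within distance $R$ of $c_T$ is within $\varepsilon_0/3$ of a covered point. This gives the count.

Let $T'$ be within distance $R$ of $T$. Following the segment from $c_T$ to $c_{T'}$, we find a sequence of $O(R)$ triangles from $T$ to $T'$ in which consecutive ones, as sets, are at most $\varepsilon_0$ apart. The distance between two non-overlapping triangles, as sets, is attained at a vertex of one of them. By Lemma \ref{lem:compact}(c), consecutive triangles therefore lie in a common wheel, and so are at most three partner steps apart.

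(b) Identify the sides of $t$ with those of $T$, in cyclic order. Any chain of $O(n)$ adjacent tiles from $t$ can then be followed by a chain of partners from $T$. A partner step has length less than $1$, so for large $C_3$ we meet only regular triangles. Define $\pi$ by following shortest chains.

Any two shortest chains with the same ends are related by moves that replace three steps around a vertex by the three steps around its other side. This is the word property for the affine Coxeter group $\tilde A_2$ \cite[Theorem 3.3.1]{BB}. Wheels close after six steps, so these moves do not change the result, and $\pi$ is well defined. For any two adjacent tiles, a shortest chain to one of them extends to a shortest chain to the other. Hence $\pi$ respects adjacency.
\end{proof}

\begin{lemma}\label{lem:cross}
In the setting of Lemma \ref{lem:develop}, let $T'$ be within distance $R$ of $T$. Take a wheel of $T$ and a wheel of $T'$, and suppose that all their corners have arms of length $n$. Then the two wheels have the same sign.
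\end{lemma}

\begin{proof}
The map $\pi$ sends the six corners at a vertex to a wheel. Give the vertex the sign of that wheel. Lifting the chain in Lemma \ref{lem:develop}(a), we find vertices $z$ and $z'$, at graph distance at most $n$, that correspond to our two wheels. Since $\pi$ commutes with $\Phi_1$ and $\Phi_2$, arms also lift. Thus from each of $z$ and $z'$, and for each pair of consecutive lattice directions, there is a path of constant sign that takes $n$ steps in those two directions.

Choose lattice coordinates in which the six directions are, in cyclic order,
\[
(1,0),\quad(0,1),\quad(-1,1),\quad(-1,0),\quad(0,-1),\quad(1,-1).
\]
We may assume that $z=(0,0)$ and $z'=(x_0,y_0)$, with $x_0,y_0\geq0$ and $x_0+y_0\leq n$. Let
\[
\Delta:=\{(x,y):x\geq0,\ y\geq0,\ x+y\leq x_0+y_0\}.
\]
We use three of the paths, each of which stays in $\Delta$ for the stated number of steps.
\begin{itemize}
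\item From $z$, the directions $(1,0)$ and $(0,1)$ lead to the side $x+y=x_0+y_0$ in $x_0+y_0$ steps.
\item From $z'$, the directions $(-1,1)$ and $(-1,0)$ lead to the side $x=0$ in $x_0$ steps.
\item From $z'$, the directions $(0,-1)$ and $(1,-1)$ lead to the side $y=0$ in $y_0$ steps.
\end{itemize}
The last two paths together join the two sides of $\Delta$ through $z$. By planarity they meet the first path, which joins $z$ to the opposite side. The paths share a vertex, and it has both the sign of $z$ and the sign of $z'$.
\end{proof}

It remains to combine these lemmas.

\begin{proof}[Proof of Theorem \ref{thm:chiral}]
We work on the event in \eqref{eq:W}. Put $\rho:=R\sqrt\delta$ and $\lambda:=\rho^{-1/5}$. Since $R\geq1$, we have $\lambda\leq\delta^{-1/10}$. We may assume $\lambda\geq2$, as otherwise all triangles can be discarded. Let $n$ be as in Lemma \ref{lem:develop}, and discard three classes of triangles.
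\begin{enumerate}
\item Those that are not $\lambda$-good. By Lemma \ref{lem:good} there are at most $CN/\log\lambda$.
\item Those within distance $C_3R$ of an irregular triangle. By \eqref{eq:irregular} there are at most $CR^2\delta N=C\rho^2N$.
\item Those of the remaining triangles that have, in one of their wheels, a corner with no arm of length $n$. By Lemma \ref{lem:good}, and Lemma \ref{lem:arms} with $h=\lambda^{-2}\sqrt\delta$, there are at most $C\lambda^2\rho N=C\rho^{3/5}N$.
\end{enumerate}
In total we discard at most $CN/\log(1/\rho)$ triangles.

If two remaining triangles are within distance $R$, their wheels have the same sign by Lemma \ref{lem:cross}. By Lemma \ref{lem:good}, this sign is the handedness of both.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
In the previous proof we discard $o(N)$ triangles. So there are $o(NR^2)$ pairs at distance at most $R$ that involve a discarded triangle. By Lemma \ref{lem:develop}(a), each remaining triangle has at least $cR^2$ triangles within distance $R$. It follows that $M_R=\chi(T)+o(1)$ for all but $o(N)$ choices of the central triangle $T$. Thus $|M_R|\to1$ in probability. The law of $M_R$ is symmetric, since $\Lambda$ has a mirror symmetry.
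\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} A. Bj\"orner and F. Brenti, \emph{Combinatorics of Coxeter Groups}, Springer, 2005.

\bibitem{BLRW} L. Bowen, R. Lyons, C. Radin and P. Winkler, Fluid-solid transition in a hard-core system, \emph{Phys. Rev. Lett.} 96 (2006), 025701.

\bibitem{BMP} L. Bowen, M. Michelen and W. Perkins, A phase transition for the hard sphere model on the hyperbolic plane, arXiv:2607.23873.

\bibitem{CS} S. P. Carmichael and M. S. Shell, A simple mechanism for emergent chirality in achiral hard particle assembly, \emph{J. Chem. Phys.} 139 (2013), 164705.

\bibitem{CHS} J. T. Chalker, P. C. W. Holdsworth and E. F. Shender, Hidden order in a frustrated system: properties of the Heisenberg Kagom\'e antiferromagnet, \emph{Phys. Rev. Lett.} 68 (1992), 855--858.

\bibitem{DCST} A. Donev, R. Connelly, F. H. Stillinger and S. Torquato, Underconstrained jammed packings of nonspherical hard particles: ellipses and ellipsoids, \emph{Phys. Rev. E} 75 (2007), 051304.

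\bibitem{GQD} A. P. Gantapara, W. Qi and M. Dijkstra, A novel chiral phase of achiral hard triangles and an entropy-driven demixing of enantiomers, \emph{Soft Matter} 11 (2015), 8684--8691.

\bibitem{HP} D. Hadas and R. Peled, Columnar order in random packings of $2\times2$ squares on the square lattice, arXiv:2206.01276.

\bibitem{KT} A. Knutson and T. Tao, The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture, \emph{J. Amer. Math. Soc.} 12 (1999), 1055--1090.

\bibitem{MV} Y. Mart\'inez-Rat\'on and E. Velasco, Cell theories for the chiral crystal phase of hard equilateral triangles, arXiv:2407.06895.

\bibitem{Minty} G. J. Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} 29 (1962), 341--346.

\bibitem{Ruelle} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{SW} Z. W. Salsburg and W. W. Wood, Equation of state of classical hard spheres at high density, \emph{J. Chem. Phys.} 37 (1962), 798--804.

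\bibitem{ZBM} K. Zhao, R. Bruinsma and T. G. Mason, Local chiral symmetry breaking in triatic liquid crystals, \emph{Nature Commun.} 3 (2012), 801.
\end{thebibliography}

\end{document}
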